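\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\sH}{\mathrm{H}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\res}{\restriction}
\newcommand{\dfc}{\mathrm{def}}

\begin{document}

\title[Markov fields over free groups]{Markov fields over free groups with weak spatial mixing are isomorphic to Bernoulli shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ornstein theory, Friedman--Ornstein theorem, Bernoulli shift, free group, Markov chain, weak spatial mixing, direct factor}
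\subjclass[2020]{37A35, 37A15, 60K35}

\begin{abstract}
We prove that an invariant Markov random field over a finitely generated free group is isomorphic to a Bernoulli shift whenever it has weak spatial mixing. This extends the Friedman--Ornstein theorem on mixing Markov chains from $\Z$ to free groups. It follows that continuous direct factors and continuous roots of Bernoulli shifts over free groups are Bernoulli.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a countable group. For any set $L$, the group acts on $L^G$ by $(g \cdot x)(h) = x(g^{-1} h)$. When $L^G$ carries a product measure $\lambda^G$ this action is a \emph{Bernoulli shift}, and the Shannon entropy $\sH(\lambda)$ is its \emph{base entropy}. We call a probability-measure-preserving action \emph{Bernoulli} if it is isomorphic to a Bernoulli shift. The one-point action is allowed.

Ornstein classified the Bernoulli shifts over $\Z$ by base entropy \cite{Or70a}. Much of the value of his theory lies in its tests for recognizing Bernoulli actions. The first of these had the following consequence.

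\begin{thm*}[Friedman--Ornstein, 1970 \cite{FO70}]
Every mixing finite-state Markov chain over $\Z$ is Bernoulli.
\end{thm*}

Closure properties of the class of Bernoulli actions followed.

\begin{thm*}[Ornstein \cite{Or70b,Or74}]
Factors and roots of Bernoulli actions of $\Z$ are Bernoulli.
\end{thm*}

Ornstein and Weiss carried this theory over to amenable groups \cite{OW87}. Parts of it are now available beyond them. Bowen's $f$-invariant shows that base entropy classifies Bernoulli shifts over free groups \cite{Bo10a}. Seward proved Sinai's factor theorem for all countably infinite groups \cite{Se20}, and proposed an Ornstein theory for non-amenable groups as a long-term goal.

On the recognition problem, the best known results are negative. Popa found factors of Bernoulli shifts that are not Bernoulli \cite{Po06}, and Austin showed that some of these are not even direct factors \cite{Au16}. Bowen found mixing Markov chains over free groups that are not Bernoulli, and asked for a classification of such chains \cite{Bo10b,Bo10c}. The closest positive results concern algebraic actions \cite{LS22,MRV13}, or have a weaker conclusion such as being orbit equivalent to a Bernoulli shift \cite{Bo17} or being a factor of one \cite{Ly17,OAI26}.

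From now on $G$ is the free group on $s_1, \ldots, s_r$. We write $D_n$ and $S_n$ for the ball and the sphere of radius $n$ about the identity. Let $A$ be a finite set and let $\mu$ be an invariant probability measure on $A^G$. It is a \emph{Markov random field} if there is $k$ such that, for every finite $F \subseteq G$, the conditional law of $x \res F$ given $x \res (G \setminus F)$ depends only on $x \res (F D_k \setminus F)$. Hard constraints are permitted. It has \emph{weak spatial mixing} if there are constants $c > 0$ and $C_m$ such that
$$\big| \mu\big(E \mid x \res (G \setminus D_n)\big) - \mu(E) \big| \leq C_m e^{-c n} \quad \text{almost surely}$$
for all $m$ and $n$ and every event $E$ depending only on $x \res D_m$. A finite-state Markov chain over $\Z$ has this property exactly when it is mixing. So the case $r = 1$ of our main theorem is the result of Friedman and Ornstein stated above.

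\begin{thm} \label{thm:main}
Let $G$ be a finitely generated free group and let $\mu$ be an invariant Markov random field on $A^G$ with weak spatial mixing. Then $G \acts (A^G, \mu)$ is isomorphic to the Bernoulli shift whose base entropy is the $f$-invariant of $\mu$.
\end{thm}

We assume no positivity, monotonicity, or smallness of the interaction. We also assume nothing about $\mu$ conditioned on nearby sites. That would be strong spatial mixing, which on trees is a strictly stronger property \cite[Appendix B]{SST14}.

The theorem settles Bowen's classification problem within this class. It also computes Rokhlin and sofic entropy there, since both are known for Bernoulli shifts (see \cite{Se20}).

\begin{cor}
Two invariant Markov random fields over $G$ with weak spatial mixing are isomorphic if and only if they have the same $f$-invariant. For each such field the $f$-invariant equals the Rokhlin entropy, and it equals the sofic entropy with respect to every sofic approximation.
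\end{cor}

The hypothesis holds for the standard spin systems throughout their regions of non-critical Gibbs uniqueness.

\begin{cor} \label{cor:models}
Let $r \geq 2$. The following Markov chains on the Cayley tree of $G$ are Bernoulli:
\begin{enumerate}
\item[\rm (i)] the hard-core model with activity less than $(2r-1)^{2r-1} / (2r-2)^{2r}$;
\item[\rm (ii)] the uniform proper $q$-coloring, for $q \geq 2r + 1$;
\item[\rm (iii)] the Ising and Potts chains, ferromagnetic or not, whenever the Gibbs measure is unique and the second eigenvalue $\theta$ satisfies $(2r-1) |\theta| < 1$.
\end{enumerate}
\end{cor}

We also recover Ornstein's closure properties when the given isomorphism is a block code.

\begin{cor} \label{cor:direct}
Let $\mu$ and $\mu'$ be $G$-invariant probability measures on $A^G$, and let $(L, \lambda)$ be a finite probability space. Then $G \acts (A^G, \mu)$ is Bernoulli in each of the following cases:
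\begin{enumerate}
\item[\rm (i)] some continuous $G$-equivariant injection $L^G \to A^G \times A^G$ takes $\lambda^G$ to $\mu \times \mu'$;
\item[\rm (ii)] for some finite-index subgroup $H \leq G$, some continuous $H$-equivariant injection $L^H \to A^G$ takes $\lambda^H$ to $\mu$.
\end{enumerate}
\end{cor}

We do not prove these statements for merely measurable isomorphisms. This and the other limits of our method are discussed in Section \ref{sec:discuss}.

Let us describe the proof. Write $\B(t)$ for the Bernoulli shift of base entropy $t$. A Markov chain $X$ can be run on any suitably labeled forest. We first show that deleting a set of edges of density $\delta$ does not change the resulting action, up to Bernoulli direct factors of entropy $O(\delta)$. Deleting every edge gives $X \times \B(a) \cong \B(b)$, and the main difficulty is to cancel $\B(a)$. Over $\Z$ one would appeal to Ornstein's theorem on factors, which rests on the Rokhlin lemma.

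Our substitute for the Rokhlin lemma is Theorem \ref{thm:rewire}. The Cayley tree cannot be broken up by removing few edges. However, it can be \emph{rewired}, a few edges at a time, into many non-interacting forests that are each almost $2r$-regular and each occupy a small fraction of $G$. These can then be dismantled one after another. Only a small density of edges is missing at any moment, so one small auxiliary Bernoulli shift can be reused at every step. Finally we find that shift inside $X$.

Several ingredients are borrowed. The transfer of Thouvenot's theory from $\Z$ to $G$ through the full group is taken from \cite{Se20}. The decomposition in Lemma \ref{lem:mixture} is in the spirit of Kalikow \cite{Ka90}, and the chain count in Proposition \ref{prop:cut} is a clan-of-ancestors argument \cite{FFG01}. The markers are of the kind used by Keane and Smorodinsky \cite{KS79}. Splitting a graph by moving one edge at a time recalls the interpolation method for sparse random graphs \cite{BGT13}. Bowen \cite{Bo17} also alters the Cayley tree beneath a Markov chain, but his alterations depend on the configuration and yield orbit equivalences.

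\section{Preliminaries} \label{sec:prelim}

We assume $r \geq 2$ from here on. Actions are probability-measure-preserving actions of $G$ on standard spaces. Two extensions of $Y$ are isomorphic \emph{over $Y$} if some isomorphism between them commutes with the maps to $Y$.

Bernoulli shifts over $G$ with equal base entropy are isomorphic \cite{Or70a,St75}. So $\B(t)$ is well defined and $\B(s) \times \B(t) \cong \B(s + t)$. We use three theorems of Bowen.
\begin{enumerate}
\item[(B1)] The $f$-invariant is an isomorphism invariant of actions having a generating partition of finite entropy. It is additive under direct products, and $f(\B(t)) = t$ \cite{Bo10a}.
\item[(B2)] A factor of a Bernoulli shift having a finite generating partition satisfies $f \geq 0$ \cite{Bo10c}.
\item[(B3)] Every non-trivial Bernoulli shift over $G$ factors onto every Bernoulli shift over $G$ \cite{Bo11}.
\end{enumerate}

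An \emph{independent extension} of $Y$ is an invariant measure on $Y \times \N^G$, projecting to the measure on $Y$, under which the coordinates $(w(g))_{g \in G}$ are conditionally independent given $y \in Y$. Its \emph{entropy} is $\sH(w(1_G) \mid Y)$.

\begin{lem} \label{lem:indep}
If $Y$ is free and ergodic, then every independent extension of $Y$ of entropy $t < \infty$ is isomorphic over $Y$ to $Y \times \B(t)$.
\end{lem}

\begin{proof}
By revealing the sets $w^{-1}(0), w^{-1}(1), \ldots$ in turn, we write the extension as an increasing tower of two-valued independent extensions whose entropies sum to $t$. So we may assume that $w$ is two-valued. Let $\xi$ be the partition determined by $w(1_G)$.

The full group of $Y$ contains an ergodic transformation $S$ \cite[Thm. 3.5]{Ke10}, and by Dye's theorem we can take $S$ to have entropy zero. Lift $S$ to the extension using the same cocycle. The $S$-translates of $\xi$ are conditionally independent given $Y$. So together with $Y$ they generate an ergodic $S$-system which is very weak Bernoulli relative to $Y$. Thouvenot's theorem \cite{Th75a,Th75b} (see also \cite{Ki84}) says that such a system splits. That is, there is a finite partition $\zeta$ with $\sH(\zeta) = t$ whose $S$-translates are independent of one another and of $Y$, and which together with $Y$ generate the same $S$-system.

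Given $y$, the restrictions of $w$ to distinct $S$-orbits are independent. Hence all $G$-translates of $\zeta$ are independent of one another and of $Y$, as in \cite[Section 4]{Se20}. Together with $Y$ they generate $\xi$.
\end{proof}

A \emph{Markov chain} is an invariant measure on $A^G$ under which, given $x(1_G)$, the restrictions of $x$ to the $2r$ branches of the Cayley tree at $1_G$ are independent.

\begin{lem} \label{lem:chain}
Every invariant Markov random field with weak spatial mixing is isomorphic to a Markov chain with weak spatial mixing.
\end{lem}

\begin{proof}
Let $k$ be the range of the field. Conditioned on $x \res D_k$ and $x \res (G \setminus D_n)$, the restrictions of $x$ to the parts of $D_n \setminus D_k$ lying in different branches are independent. Letting $n \to \infty$ and using weak spatial mixing, we see that the branches are independent given $x \res D_k$. So the process $g \mapsto (g^{-1} \cdot x) \res D_k$ is a Markov chain. It inherits weak spatial mixing.
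\end{proof}

Until Section \ref{sec:discuss} we fix a Markov chain $X = (A^G, \mu)$ with weak spatial mixing. Let $\pi$ be the law of $x(1_G)$. We may assume that $\pi$ is strictly positive and that $|A| \geq 2$. Put $P_g(\alpha, \beta) = \mu(x(g) = \beta \mid x(1_G) = \alpha)$, and let $I_i$ be the mutual information between $x(1_G)$ and $x(s_i)$. All patterns we consider have positive probability, and all configurations contain only such patterns.

By a \emph{forest} we mean a countable graph $T$ with no cycles, whose edges are oriented and labeled by $1, \ldots, r$, such that each vertex has at most one incoming and at most one outgoing edge of each label. An example is the Cayley tree, with an edge labeled $i$ from $g$ to $g s_i$. For a vertex $v$ and $g \in G$, we write $v * g$ for the end of the path from $v$ that spells the reduced word $g$, if this path exists. This identifies the component of $v$ with a subtree of the Cayley tree. Let $\mu_T$ be the measure on $A^{V(T)}$ under which the components are independent and each has the corresponding marginal of $\mu$. By weak spatial mixing, $\mu_T$ has trivial tail.

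Let $Z$ be the Bernoulli shift with base $[0,1]^\N$. An \emph{invariant forest} is a measurable equivariant assignment $z \mapsto T(z)$ of a forest with $V(T(z)) \subseteq G$, which depends on only finitely many of the coordinates of $[0,1]^\N$. Its edges need not be edges of the Cayley tree. Let $d_0(T)$ be the probability that $1_G$ is a vertex. Let $d_i(T)$ be the probability that $1_G$ has an outgoing edge labeled $i$. By mass transport this is also the probability of an incoming one. The \emph{deficiency} of $T$ is
$$\dfc(T) = \sum_{i=1}^r \big( d_0(T) - d_i(T) \big).$$

Let $X_T$ be the extension of $Z$ whose fiber measure over $z$ is $\mu_{T(z)}$. It is free. It is also mixing, because $Z$ is mixing and the fiber measures have trivial tail. The Cayley tree gives $Z \times X$, and the empty forest gives $Z$.

\section{Boundary influence as a mixture} \label{sec:mixture}

The purpose of this section is to show that the influence of $x(1_G)$ on a distant sphere is carried by a random set of very small expected size.

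Root the Cayley tree at $1_G$. We say that $v$ is \emph{below} $u$ if $u$ lies on the geodesic from $1_G$ to $v$. For a pattern $y$ on a subset of $S_n$ put
$$L_\alpha(y) = \mu(x(1_G) = \alpha \mid y) / \pi(\alpha).$$
This is the density of the law of $y$ given $x(1_G) = \alpha$, with respect to its unconditional law. Weak spatial mixing gives
\begin{equation} \label{eqn:wsm}
|L_\alpha(y) - 1| \leq C e^{-c n}.
\end{equation}

Let $\Pi$ be the matrix all of whose rows equal $\pi$, and set
$$a_n = \sum_{g \in S_n} \|P_g - \Pi\|,$$
where the norm of a matrix is the largest $\ell^1$-norm of a row. This sequence is submultiplicative.

We use the standard recursion for likelihoods on a tree. Suppose that $\pi$-mean-zero functions $\ell_v$ on $A$ are given for the vertices $v$ lying $k$ levels below $u$. Define
\begin{equation} \label{eqn:rec}
1 + \ell_u(\alpha) = \frac{\E \big[ \prod_v (1 + \ell_v(x(v))) \mid x(u) = \alpha \big]}{\E \big[ \prod_v (1 + \ell_v(x(v))) \big]}.
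\end{equation}
If each $1 + \ell_v$ is the normalized likelihood of some observations below $v$, then $1 + \ell_u$ is the normalized likelihood of all of them.

The formula makes sense when the $\ell_v$ take small values in a commutative unital Banach algebra. Write $\|\ell\| = \max_\alpha \|\ell(\alpha)\|$ and $t = \max_v \|\ell_v\|$. The numerator is $1 + \sum_v (P_{u^{-1} v} - \Pi) \ell_v + O(t^2)$ and the denominator is $1 + O(t^2)$. So for every $k$ and every $\theta > a_k$ there is $0 < \eta < 1$, not depending on the algebra, such that
\begin{equation} \label{eqn:contract}
t \leq \eta \quad \Longrightarrow \quad \|\ell_u\| \leq \theta t.
\end{equation}

\begin{lem} \label{lem:summable}
We have $\lim_n a_n^{1/n} < 1$.
\end{lem}

\begin{proof}
Call the limit $a$ and suppose that $a \geq 1$. Fix $b$ with $a < b < a e^{c/3}$, and fix $k$ with $a_k < b^k$. Let $\eta$ be as in (\ref{eqn:contract}) for $\theta = b^k$, and let $n$ be a multiple of $k$.

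We can choose $\alpha \in A$ and mean-zero functions $\phi_g : A \to [-1, 1]$, $g \in S_n$, with $\sum_g (P_g \phi_g)(\alpha) \geq a_n / (2 |A|)$. Consider
$$\Theta(\zeta) = \frac{\E \big[ \prod_{g \in S_n} (1 + \zeta \phi_g(x(g))) \mid x(1_G) = \alpha \big]}{\E \big[ \prod_{g \in S_n} (1 + \zeta \phi_g(x(g))) \big]} - 1.$$
Iterating (\ref{eqn:contract}) shows that $\Theta$ is holomorphic and bounded by $1$ on the disc $|\zeta| \leq \eta b^{-n}$. For real $\zeta$ in this disc, $\Theta(\zeta)$ is an average of values $L_\alpha(y) - 1$, so $|\Theta(\zeta)| \leq C e^{-c n}$.

In each half-disc, the real diameter has harmonic measure at least $1/3$ from every point of the concentric half-disc of half the radius. By the two-constants theorem, $|\Theta| = O(e^{-c n / 3})$ on $|\zeta| = \eta b^{-n} / 2$. Cauchy's estimate now gives
$$\frac{a_n}{2 |A|} \leq \Theta'(0) = O(b^n e^{-c n / 3}).$$
This contradicts the choice of $b$.
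\end{proof}

\begin{lem} \label{lem:mixture}
There are $R \geq 1$ and a probability vector $(w_J)$, indexed by a finite collection of sets $J$ that includes $\varnothing$, with the following properties.
\begin{enumerate}
\item[\rm (i)] To each $J \neq \varnothing$ there is associated a subtree $U_J \subseteq D_R$ containing $1_G$. Setting $U_\varnothing = \varnothing$, we have $\sum_J w_J |U_J| \leq 1/6$.
\item[\rm (ii)] For each $E \subseteq S_R$ and $\alpha \in A$, there are functions $\phi_J^\alpha$ on the set of patterns on $E$ with $L_\alpha = \sum_J w_J \phi_J^\alpha$. Each $\phi_J^\alpha$ has $\mu$-mean $1$, takes values in $[1/2, 3/2]$, and depends only on the coordinates in $U_J$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:summable} there is $k$ with $a_k < 1/2$. Let $\eta$ be as in (\ref{eqn:contract}) for $\theta = 1/2$, and fix $R_0$ with $2 C e^{-c R_0} \leq \eta$. Put $R = R_0 + j k$, where $j$ will be chosen later. The indices $J$ will be the subsets of $S_{jk}$.

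Consider the algebra of real functions on the set of all patterns on subsets of $S_R$. Call such a function \emph{$J$-local} if it depends only on the part of the pattern below $J$. Define
$$\|h\| = \inf \Big\{ \sum_J (1 + |J|) \|h_J\|_\infty \ : \ h = \sum_J h_J \text{ with each } h_J \text{ being $J$-local} \Big\}.$$
This is a Banach algebra norm, since $1 + |J \cup J'| \leq (1 + |J|)(1 + |J'|)$.

For $u \in D_{jk}$ let $\ell_u(\alpha)$ be the function
$$y \mapsto \mu(x(u) = \alpha \mid \text{the part of $y$ below $u$}) / \pi(\alpha) - 1.$$
These functions satisfy (\ref{eqn:rec}). For $u \in S_{jk}$ they are $\{u\}$-local, so $\|\ell_u\| \leq \eta$ by (\ref{eqn:wsm}). Applying (\ref{eqn:contract}) $j$ times, we can write $L_\alpha - 1 = \sum_J h_J^\alpha$ with $\sum_J (1 + |J|) \|h_J^\alpha\|_\infty \leq 2^{-j}$.

For $J \neq \varnothing$ put $w_J = 4 \sum_\alpha \|h_J^\alpha\|_\infty$, and discard $J$ if this is zero. Let $U_J$ be the union of the geodesics from $1_G$ to the points of $S_R$ below $J$. Then $|U_J| \leq |J| (R + |D_{R_0}|)$, so (i) holds for large $j$. Put $w_\varnothing = 1 - \sum_{J \neq \varnothing} w_J$.

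Given $E$, set $\phi_\varnothing^\alpha = 1$ and $\phi_J^\alpha = 1 + (h_J^\alpha - \E h_J^\alpha) / w_J$, where $\E$ is the $\mu$-mean over patterns on $E$. Since $\E L_\alpha = 1$, statement (ii) follows.
\end{proof}

\section{Changing one symbol} \label{sec:root}

We now change the symbol at one vertex by a random local operation which is exactly reversible. It is important that the region affected is bounded in terms of the auxiliary randomness alone.

\begin{defn}
A \emph{seed space} is a countable probability space $(\Omega, p)$ with $\sH(p) < \infty$, together with finite subtrees $D_1 \subseteq W(\omega) \subseteq G$, called \emph{windows}, satisfying $\E |W(\omega)|^2 < \infty$.
\end{defn}

For a subtree $F$ of the Cayley tree containing $1_G$, let $\mu_F^\alpha$ be $\mu_F$ conditioned on $x(1_G) = \alpha$.

\begin{prop} \label{prop:root}
There is a seed space, and there are maps $x \mapsto \Lambda_F^{\alpha \beta}(x, \omega)$ for all $F$ and all $\alpha, \beta \in A$, with the following properties.
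\begin{enumerate}
\item[\rm (i)] The map $\Lambda_F^{\alpha \beta}(\cdot, \omega)$ inspects $F$ and $x$, and alters $x$, only within $W(\omega)$.
\item[\rm (ii)] If $(x, \omega)$ has law $\mu_F^\alpha \times p$, then the law $\lambda_F^{\alpha \beta}$ of $(x, \Lambda_F^{\alpha \beta}(x, \omega))$ is a coupling of $\mu_F^\alpha$ and $\mu_F^\beta$.
\item[\rm (iii)] Exchanging the two coordinates takes $\lambda_F^{\alpha \beta}$ to $\lambda_F^{\beta \alpha}$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:mixture} with $E = F \cap S_R$, and call $F \cap D_{R-1}$ the interior. Consider the following recursive procedure, in which $y$ always denotes the current pattern on $E$.
\begin{enumerate}
\item Choose $J$ with probability $w_J \phi_J^\alpha(y) / L_\alpha(y)$.
\item Resample the interior from $\mu_F(\cdot \mid y)$.
\item Let $U = U_J \cap F$ and let $\xi$ be the current pattern on $U$. Sample $\xi'$ independently from the marginal on $U$ of $\phi_J^\beta \mu_F$. For $u \in U$, let $F_u$ be the component of $u$ after the edges of $U$ are removed from $F$. Apply the procedure independently to each $F_u$, with root $u$, to change $\xi(u)$ into $\xi'(u)$.
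\item Resample the interior from $\mu_F^\beta(\cdot \mid y)$.
\end{enumerate}
Step (3) does nothing when $J = \varnothing$.

We first describe the seeds. To perform step (1), draw a candidate $J^*$ which equals each $J \neq \varnothing$ with probability $3 w_J$ and is otherwise $\varnothing$. Accept it with probability $\phi_{J^*}^\alpha(y) / (3 L_\alpha(y)) \leq 1$, and otherwise take $J = \varnothing$. Apart from the recursive calls, only finitely many distributions on finite sets occur in the four steps. So one finite probability space $\Omega_0$, with $J^*$ as a coordinate, suffices to sample all of them.

Give each sample from $\Omega_0$ one independent child sample for every $u \in U_{J^*}$. This is a Galton--Watson tree with bounded offspring of mean at most $1/2$. Its size $N$ therefore has an exponential tail. Let $\omega$ be this tree of samples. Its entropy is $\E[N] \cdot \sH(\Omega_0)$, which is finite. Place the first sample at $1_G$, and place the child $u$ of a sample at $g$ at $g u$. Let $W(\omega)$ be the union of the balls $g D_R$ over these positions. Then $|W(\omega)| \leq N |D_R|$, the procedure terminates, and (i) holds.

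For (ii) and (iii), modify the procedure so that calls at recursion depth $n$ simply resample their whole subtree independently from the target law. The modified procedure agrees with the true one with probability tending to $1$ as $n \to \infty$, and it satisfies (ii) and (iii) when $n = 0$. By induction on $n$, we may thus assume that (ii) and (iii) hold for the recursive calls.

Off the interior, $\mu_F^\alpha$ has density $L_\alpha(y)$ with respect to $\mu_F$. So if $\tilde{x}$ is the configuration after step (2), the pair $(J, \tilde{x})$ has law $w_J \phi_J^\alpha \mu_F$. As $\phi_J^\alpha$ depends only on $\xi$, given $J$ and $\xi$ the restrictions $\tilde{x} \res F_u$ are independent, with laws $\mu_{F_u}$ conditioned on the root symbols $\xi(u)$. The whole experiment can therefore be generated as follows.

Choose $J$ with law $(w_J)$. Choose $\xi$ and $\xi'$ independently from the marginals of $\phi_J^\alpha \mu_F$ and $\phi_J^\beta \mu_F$. On each $F_u$, choose $(\tilde{x}, \tilde{x}')$ from the coupling for the root symbols $\xi(u)$ and $\xi'(u)$. If $J = \varnothing$, take instead $\tilde{x} = \tilde{x}'$ with law $\mu_F$. Finally obtain the input from $\tilde{x}$ and the output from $\tilde{x}'$ by resampling the interior under $\mu_F^\alpha$ and $\mu_F^\beta$, respectively.

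This description is symmetric under exchanging $\alpha$ with $\beta$ and the input with the output. This proves (iii), and (ii) follows.
\end{proof}

\section{Cutting edges} \label{sec:cut}

We will need to cut edges both for the measures $\mu_T$ and for a local modification of them. By a \emph{family} we mean an assignment $T \mapsto \nu_T$, where $\nu_T$ is the image of $\mu_T$ under a fixed rule that computes the symbol at $v$ from the labeled ball of some fixed radius about $v$ and the symbols in that ball. If $T_n$ decreases to $T$ by deletion of edges, then $\nu_{T_n} \to \nu_T$ weakly. For an invariant forest $T$ we write $X_T^\nu$ for the corresponding extension of $Z$. It is a factor of $X_T$, so it is free and ergodic.

\begin{defn} \label{defn:cut}
A family $\nu$ is \emph{cuttable} if there is a seed space $(\Omega, p, W)$ with the following property. For every forest $T$ and every edge $e$ of $T$, with terminal vertex $v$, there are maps $\Phi_{T,e}(\cdot, \omega)$ and $\Psi_{T,e}(\cdot, \omega)$ on configurations such that:
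\begin{enumerate}
\item[\rm (i)] they respect isomorphisms of forests, and they inspect $T$ and the configuration, and alter the latter, only within $v * W(\omega)$;
\item[\rm (ii)] the law of $(x, \Phi_{T,e}(x, \omega))$ under $\nu_T \times p$ equals the law of $(\Psi_{T,e}(x', \omega), x')$ under $\nu_{T - e} \times p$.
\end{enumerate}
\end{defn}

\begin{lem} \label{lem:mucut}
The family $\mu$ is cuttable. If $e$ has label $i$ and $(x, x')$ has the law in (ii), then $\sH(x' \mid x) - \sH(x \mid x') = I_i$.
\end{lem}

\begin{proof}
Let $e$ go from $u$ to $v$, and let $F$ be the component of $v$ in $T - e$, rooted at $v$. The map $\Phi$ samples $\beta$ from $\pi$ and applies Proposition \ref{prop:root} on $F$ to change $x(v)$ into $\beta$. The map $\Psi$ samples $\alpha$ from $P_{s_i}(x'(u), \cdot)$ and changes $x'(v)$ into $\alpha$. One extra finite-valued coordinate in the seed suffices for these samples.

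In both experiments, $x = x'$ off $F$, with law $\mu_{T \setminus F}$. Given this common part, $\alpha$ and $\beta$ are independent with laws $P_{s_i}(x(u), \cdot)$ and $\pi$, and the pair on $F$ has law $\lambda_F^{\alpha \beta}$. So the two laws agree.

Identify $A$ with a cyclic group. The difference $x' - x$ has entropy at most $\sH(p) + \E |W| \log |A| < \infty$. Hence $\sH(x' \res V \mid x \res V) \to \sH(x' \mid x)$ as the finite subtree $V$ increases to the component of $e$, and likewise with $x$ and $x'$ exchanged. When $V$ contains $e$, the difference of these two finite conditional entropies is $\sH(x' \res V) - \sH(x \res V) = I_i$.
\end{proof}

\begin{prop} \label{prop:cut}
Let $\nu$ be a cuttable family with seed law $p$. Let $T' \subseteq T$ be invariant forests with the same vertices, and put $\delta_i = d_i(T) - d_i(T')$. Then
$$X_T^\nu \times \B(a) \cong X_{T'}^\nu \times \B(a') \quad \text{over } Z$$
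for some $a, a' \leq 2 \sH(p) \sum_i \delta_i$. For $\nu = \mu$ we have $a - a' = \sum_i \delta_i I_i$.
\end{prop}

\begin{proof}
Use coordinates of $Z$ on which $T$ and $T'$ do not depend to give each $e \in T \setminus T'$ an independent uniform time $t_e \in (0, 1)$. Let $T_t$ be $T$ without the edges having $t_e \leq t$. Extend $X_T^\nu$ by independent seeds $\omega_e$ of law $p$, each attached to the terminal vertex $v_e$ of its edge. Put $W_e = v_e * W(\omega_e)$, computed in $T$.

A \emph{chain} from a vertex $o$ is a sequence $e_1, \ldots, e_n$ in $T \setminus T'$ with $o \in W_{e_1}$, with $W_{e_j} \cap W_{e_{j+1}} \neq \varnothing$ for all $j$, and with $t_{e_1} > \cdots > t_{e_n}$. Each component of $T$ embeds in the Cayley tree, and each vertex is terminal for at most $r$ edges. So for every vertex $u$, conditionally on $T$ and $T'$,
$$\sum_e \sum_{u'} \Prob(u, u' \in W_e) \leq r \, \E |W|^2.$$
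The edges of a chain are distinct, so their seeds and times are independent. The expected number of chains of length $n$ from $o$ is therefore at most $(r \E |W|^2)^n / n!$. Thus almost surely there are only finitely many chains from each vertex.

It follows that the initial configuration $x_0$ and the seeds determine a unique trajectory $(x_t)_{0 \leq t \leq 1}$ with the following two properties. Each coordinate changes only at the finitely many times $t_e$ for which it lies in $W_e$, and
$$x_{t_e} = \Phi_{T_{t_e -}, e}(x_{t_e -}, \omega_e).$$
Indeed, the history of $o$ is computed by induction along the chains from $o$.

Now condition on $z$. If only finitely many edges are cut, Definition \ref{defn:cut} shows that at each time the configuration has the law assigned by $\nu$ to the current forest. As the finite set increases to $T \setminus T'$, the history of each vertex is eventually equal to its true history. Hence $x_t$ has law $\nu_{T_t}$ and $x_{t-}$ has law $\nu_{T_{t-}}$.

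Next adjoin reverse seeds $\omega'_e$, conditionally independent given everything so far. Here $\omega'_e$ has law $p$ conditioned on the event
\begin{equation} \label{eqn:reverse}
x_{t_e -} = \Psi_{T_{t_e -}, e}(x_{t_e}, \omega'_e).
\end{equation}
Call the resulting action $\widetilde{X}$. By Definition \ref{defn:cut}(ii), $\omega'_e$ has law $p$ and is independent of $x_{t_e}$. Its conditional entropy given the transition at $e$ is thus $\sH(p) - \sH(x_{t_e -} \mid x_{t_e})$. Two applications of Lemma \ref{lem:indep} give $\widetilde{X} \cong X_T^\nu \times \B(a)$ over $Z$, where
$$a = \int_Z \sum_{e \, : \, v_e = 1_G} \big( 2 \sH(p) - \sH(x_{t_e -} \mid x_{t_e}) \big) \, dz.$$

We claim that $\widetilde{X}$ has the same description with time reversed. The pair $(\omega'_e, x_{t_e})$ is independent of the seeds with later times. So $\omega'_e$ is independent of the joint collection consisting of $x_1$ and all reverse seeds with later times. Ordering any finite set of edges by time, we find that the $\omega'_e$ are independent of one another and of $x_1$. The chain count applies to them with the order of times reversed. By (\ref{eqn:reverse}), the trajectory is therefore a function of $z$, $x_1$, and $(\omega'_e)$.

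Moreover, given the trajectory and all other seeds of both kinds, $\omega_e$ has law $p$ conditioned on producing the transition at $e$. This law depends only on $z$ and the trajectory. So the $\omega_e$ are conditionally independent given $z$, $x_1$, and $(\omega'_e)$. This proves the claim.

Lemma \ref{lem:indep} now gives $\widetilde{X} \cong X_{T'}^\nu \times \B(a')$ over $Z$, where $a'$ is defined like $a$ but with $\sH(x_{t_e} \mid x_{t_e -})$. The last statement follows from Lemma \ref{lem:mucut}.
\end{proof}

\section{Rewiring the Cayley tree} \label{sec:rewire}

This section does not involve the Markov chain. Call two invariant forests \emph{adjacent} if one is obtained from the other either by deleting edges or by deleting isolated vertices.

\begin{thm} \label{thm:rewire}
For every $\epsilon > 0$ there is a finite sequence of invariant forests, beginning with the Cayley tree and ending with the empty forest, in which consecutive terms are adjacent and every term has deficiency at most $\epsilon$.
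\end{thm}

\begin{proof}
Choose an integer $M \geq 2$ with $3 r / M \leq \epsilon$, and put $\eta = 1/M$. Choose $m$ with $3 M / \sqrt{m} \leq \eta$. For a large integer $N$, consider the $r m$ positive words
$$\prod_{k=1}^N s_1^{l N + k} s_2, \qquad 1 \leq l \leq r m.$$
List them as $g_{i,j}$ with $1 \leq i \leq r$ and $1 \leq j \leq m$. Each has length at least $N^2$.

Put $Q = 2 (r m + 1) N + 1$. Any two distinct geodesics of the form $[h, h g_{i,j}]$ in the Cayley tree share at most $Q$ edges. Indeed, both traverse their common segment in the same direction, and a longer segment would contain a subword $s_2 s_1^n s_2$. Such a subword determines the word and the position within it. Take $N$ so large that $N^2 \geq 5 Q$ and $3 (1 - \eta)^Q \leq \eta$. Less than half of any word can then cancel against another, so the $g_{i,j}$ freely generate a free group.

We first construct the new edges. Color the points of $G$ independently and uniformly with $M$ colors. For each $i$, go through $j = 1, \ldots, m$ in order. At stage $j$, draw an edge labeled $i$ from $h$ to $h g_{i,j}$ whenever these points have the same color, $h$ has no outgoing edge labeled $i$ yet, and $h g_{i,j}$ has no incoming one.

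Fix $i$ and a color. Let $U$ be the event that $1_G$ has this color and receives no outgoing edge labeled $i$, and define $V$ likewise for incoming edges. By mass transport they have the same probability $u$. By construction $U \cap g_{i,j} \cdot V = \varnothing$ for every $j$. The Koopman representation on the mean-zero functions on $Z$ is a multiple of the regular representation. By Kesten's theorem \cite{Kes59}, $\sum_j g_{i,j}$ has norm at most $2 \sqrt{2m - 1} \leq 3 \sqrt{m}$ there. So $0 \geq m u^2 - 3 \sqrt{m} \, u$, which gives $u \leq 3 / \sqrt{m}$. Summing over colors, the edges drawn with label $i$ have density at least $1 - \eta$.

Independently of the colors, declare each edge of the Cayley tree \emph{closed} with probability $\eta$, independently. Call the other edges of the Cayley tree \emph{old}. Call a drawn edge \emph{new} if its geodesic has a closed edge among its first $Q$ edges, another among its last $Q$ edges, and a third that is not among its first or last $2Q$ edges. For each label, the new edges have density at least $1 - 2 \eta$.

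We claim that the old and new edges together contain no cycle. Contract the old edges of the Cayley tree. This gives a tree whose edges are the closed ones. A cycle would have to use a new edge. It would therefore project to a closed path $\gamma_1 \cdots \gamma_n$ in the contracted tree, with $n \geq 1$, where the $\gamma_k$ are the projections of the geodesics of distinct new edges. Each $\gamma_k$ is non-backtracking.

If any edges cancel between $\gamma_k$ and $\gamma_{k+1}$, then they lie in the common segment of the two geodesics, and they include the last edge of $\gamma_k$ and the first edge of $\gamma_{k+1}$. So they lie among the $2Q$ edges at the relevant end of each geodesic. Thus a middle edge of every $\gamma_k$ survives, and the reduced path is non-empty. In a tree such a path is not closed. This proves the claim.

Say that an old edge and a new edge \emph{conflict} if they have the same label and share their initial vertex or their terminal vertex. Each edge conflicts with at most two others. The components of the conflict graph are almost surely finite. Indeed, they lie in alternating paths or cycles determined by the colors alone, and these are broken independently at the closed edges.

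Give each component an independent uniform number in $\{1, \ldots, M\}$. For $0 \leq k \leq M$, let $T_k$ have vertex set $G$. Let its edges be the new edges of the components numbered at most $k$, together with the old edges of the other components. By the claim, each $T_k$ is an invariant forest. We have $d_i(T_k) \geq 1 - 2 \eta$ and $d_i(T_k \cap T_{k+1}) \geq 1 - 3 \eta$. So the Cayley tree, followed by
$$T_0, \ T_0 \cap T_1, \ T_1, \ T_1 \cap T_2, \ \ldots, \ T_M,$$
is a sequence of adjacent forests of deficiency at most $3 r \eta$.

Every edge of $T_M$ joins two points of the same color. Now take the colors one at a time. For each, first delete the edges joining points of that color, and then delete those points. The colors not yet treated contribute at most $2 r \eta$ to the deficiency, and the current color contributes at most $r \eta$. We arrive at the empty forest.
\end{proof}

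\section{The isomorphism theorem} \label{sec:main}

We first find a Bernoulli direct factor of $X$ that is defined by a local rule.

\begin{lem} \label{lem:marker}
There are $n < \rho$ and distinct patterns $q_0, q_1$ on $D_\rho$, of positive probability and agreeing outside $D_n$, with the following property. If $0 < |g| \leq \rho + n$, then no configuration shows one of these patterns centered at $1_G$ and one centered at $g$.
\end{lem}

\begin{proof}
By (\ref{eqn:wsm}) there is $n$ with $L_\alpha(y) \geq 1/2$ for all $\alpha$ and all patterns $y$ on $S_n$. So there are distinct patterns $p_0, p_1$ on $D_n$ that agree on $S_n$. Also, given the pattern on $S_n$, every value of $x(1_G)$ has probability at most $1 - \kappa$, where $\kappa = \min \pi / 2$.

For $0 < |g| \leq \rho + n$ put $O_g = (D_\rho \setminus D_n) \cap g (D_\rho \setminus D_n)$. Let $E_g$ be the event that $x(h) = x(g^{-1} h)$ for all $h \in O_g$. The size of $O_g$ grows exponentially in $\rho$, uniformly in $g$, because $D_\rho \cap g D_\rho$ contains a ball of radius $\lfloor (\rho - n) / 2 \rfloor$. Only $O(\rho)$ points $h \in O_g$ are within distance $n$ of $g^{-1} h$, since such points are within distance $n$ of the axis of $g$.

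So for large $\rho$ we can greedily choose $K \subseteq O_g$ with $|K| \geq \rho^2$ such that the balls $h D_n$, $h \in K$, are disjoint from one another and from $g^{-1} K$. Conditioning on $x$ outside the balls $h D_{n-1}$ gives $\mu(E_g) \leq (1 - \kappa)^{\rho^2}$. There are only exponentially many $g$. Hence for large $\rho$ some pattern $q_0$ on $D_\rho$ extends $p_0$ and avoids every $E_g$. Obtain $q_1$ from $q_0$ by replacing $p_0$ with $p_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:chain} it suffices to treat our fixed chain $X$. Take $n$, $\rho$, $q_0$, and $q_1$ from Lemma \ref{lem:marker}. A vertex $v$ of a forest $T$ is \emph{complete} if $v * g$ exists for every $g \in D_\rho$. For an invariant forest, let $d^\circ(T)$ be the probability that $1_G$ is a complete vertex. An incomplete vertex is within distance $\rho$ of a vertex of degree less than $2r$. So mass transport gives
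\begin{equation} \label{eqn:complete}
0 \leq d_0(T) - d^\circ(T) \leq 2 |D_\rho| \, \dfc(T).
\end{equation}

A complete vertex is a \emph{marker of type $j$} for a configuration $x$ if $x$ shows $q_j$ around it. The $n$-ball of one marker never meets the $\rho$-ball of another. So changing the types of any set of markers destroys no marker. As the change can be undone in the same way, it also creates none.

Let $N_T(x)$ be the configuration obtained by giving every marker type $0$, and let $\nu_T$ be the image of $\mu_T$ under $N_T$. This is a family. By the Markov property, given $N_T(x)$ the types are independent coins with odds $\mu(q_0) : \mu(q_1)$. Let $\gamma > 0$ be the entropy of this coin multiplied by $\mu(q_0) + \mu(q_1)$.

Write $Y_T = X_T^\nu$, and let $Y$ be the factor of $X$ obtained by applying this rule on the Cayley tree. Then $Y$ is a non-trivial mixing action of a torsion-free group, so it is free. Lemma \ref{lem:indep} gives
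\begin{equation} \label{eqn:split}
X \cong Y \times \B(\gamma), \qquad X_T \cong Y_T \times \B(\gamma \, d^\circ(T)) \quad \text{over } Z.
\end{equation}

\begin{claim} \label{claim:cut}
The family $\nu$ is cuttable.
\end{claim}

\begin{proof}[Proof of Claim]
Let $\Phi$ and $\Psi$ be the maps for $\mu$. Given a sample of $\nu_T$, toss coins to assign types to its markers, apply $\Phi_{T,e}$, and then apply $N_{T-e}$. For the reverse map, assign types in $T - e$, apply $\Psi_{T,e}$, and then apply $N_T$. Both experiments produce the law of $(N_T(x), N_{T-e}(x'))$, where $(x, x')$ is as in Lemma \ref{lem:mucut}.

It remains to check locality. At distance greater than $\rho$ from $v * W(\omega)$, the configurations $x$ and $x'$ have the same markers with the same types. So the input and output agree at distance greater than $2 \rho$. Within that distance, the output is determined by $\omega$ together with the forest, the input, and the coins within distance $6 \rho$. We may therefore use the window $W(\omega) D_{6 \rho}$, adding to the seed one coin for each point of this window.
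\end{proof}

Suppose that an extension $\widetilde{Y}$ of $Z$ satisfies $\widetilde{Y} \times \B(a) \cong Z \times \B(b)$ over $Z$ for some finite $a$ and $b$. We then put $h(\widetilde{Y}) = b - a$. To see that this is well defined, suppose that $Z \times \B(s) \cong Z \times \B(t)$ over $Z$. By (B3) we can pull this isomorphism back along a factor map $\B(1) \to Z$. This gives $\B(1 + s) \cong \B(1 + t)$, so $s = t$ by (B1).

Put $h_0 = \sH(\pi) - \sum_i I_i - \gamma$.

\begin{claim} \label{claim:entropy}
We have $h(Z \times Y) = h_0 \geq 0$. There is a constant $C'$ such that, for every invariant forest $T$, the number $h(Y_T)$ is defined and is at most $h_0 + C' \dfc(T)$.
\end{claim}

\begin{proof}[Proof of Claim]
If $T'$ has no edges, then $X_{T'} \cong Z \times \B(\sH(\pi) d_0(T'))$ over $Z$ by Lemma \ref{lem:indep}. Applying Proposition \ref{prop:cut} to delete every edge of $T$, we get $h(X_T) = \sH(\pi) d_0(T) - \sum_i I_i d_i(T)$. By (\ref{eqn:split}),
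$$h(Y_T) = h_0 \, d_0(T) + \sum_i I_i \big( d_0(T) - d_i(T) \big) + \gamma \big( d_0(T) - d^\circ(T) \big).$$
For the Cayley tree this says that $h(Z \times Y) = h_0$. Pulling back along $\B(1) \to Z$, we see that $Y$ is a factor of a Bernoulli shift and that $f(Y) = h_0$. So $h_0 \geq 0$ by (B2). The upper bound now follows from (\ref{eqn:complete}).
\end{proof}

\begin{claim} \label{claim:small}
For every $t > 0$ we have $Z \times Y \times \B(t) \cong Z \times \B(h_0 + t)$ over $Z$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $p$ be the seed law from Claim \ref{claim:cut}, and put $\epsilon = t / (C' + 2 \sH(p))$. For an invariant forest $T$ of deficiency at most $\epsilon$, define
$$b(T) = h_0 + t - h(Y_T), \qquad \widehat{Y}_T = Y_T \times \B(b(T)).$$
By Claim \ref{claim:entropy}, $b(T) \geq 2 \sH(p) \epsilon$. We check that $\widehat{Y}_T \cong \widehat{Y}_{T'}$ over $Z$ whenever $T' \subseteq T$ are adjacent and both have deficiency at most $\epsilon$.

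Suppose that $T'$ is obtained by deleting edges. Their total density is at most $\dfc(T') \leq \epsilon$. So Proposition \ref{prop:cut} gives $Y_T \times \B(a) \cong Y_{T'} \times \B(a')$ with $a \leq b(T)$. As $h$ is well defined, $b(T) - a = b(T') - a'$. Multiplying both sides by $\B(b(T) - a)$ gives the required isomorphism.

Suppose instead that $T'$ is obtained by deleting isolated vertices. Then $Y_T \cong Y_{T'} \times \B(a')$ for some $a'$ by Lemma \ref{lem:indep}, and we conclude in the same way with $a = 0$.

By Theorem \ref{thm:rewire}, the Cayley tree and the empty forest give isomorphic extensions $\widehat{Y}_T$. These are the two sides of the claim.
\end{proof}

Apply Claim \ref{claim:small} with $t = \gamma / 2$. By (B3), we can pull the isomorphism back along a factor map $\B(\gamma / 2) \to Z$. Together with (\ref{eqn:split}) this gives
$$X \cong \B(\gamma / 2) \times Y \times \B(\gamma / 2) \cong \B(\gamma / 2) \times \B(h_0 + \gamma / 2) \cong \B \Big( \sH(\pi) - \sum_i I_i \Big).$$
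By (B1), the base entropy is $f(X)$.
\end{proof}

\section{Further results and discussion} \label{sec:discuss}

We first deduce the closure properties.

\begin{proof}[Proof of Corollary \ref{cor:direct}]
Let $H \leq G$ have finite index, and let $\psi$ be a continuous $H$-equivariant injection from $L^H$ into a full shift over $G$. Let $w$ have law $\lambda^H$ and put $x = \psi(w)$. By compactness there is $k$ such that $x(g)$ is determined by $w$ within distance $k$ of $g$, and $w(h)$ is determined by $x$ within distance $k$ of $h$. In particular $x \res D_m$ is independent of $x \res (G \setminus D_{m + 2k})$. So $x$ has weak spatial mixing.

Let $F \subseteq G$ be finite. Specifying $x$ off $F$ is equivalent to specifying $w$ off $F D_k$ together with $x$ on $F D_{2k} \setminus F$. The pattern $x \res F D_{2k}$ involves only the values of $w$ in $F D_{3k}$. Those values that lie outside $F D_k$ are determined by $x \res (F D_{4k} \setminus F)$. Since $w$ has independent coordinates, $x$ is a Markov random field of range $4k$.

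This proves (ii), by Theorem \ref{thm:main}. In case (i) it shows that $\mu \times \mu'$ is a Markov random field with weak spatial mixing. By independence, both properties pass to $\mu$.
\end{proof}

For Markov chains, the hypothesis of Theorem \ref{thm:main} can be verified without estimating a rate.

\begin{prop} \label{prop:test}
A Markov chain has weak spatial mixing if and only if $\sum_{g \in G} \|P_g - \Pi\| < \infty$ and $L_\alpha(y) \to 1$ as $n \to \infty$, uniformly over $\alpha \in A$ and patterns $y$ on $S_n$.
\end{prop}

\begin{proof}
Necessity follows from (\ref{eqn:wsm}) and Lemma \ref{lem:summable}. Conversely, choose $k$ with $a_k < 1/2$. Uniform convergence makes the functions $\ell_v$ smaller than $\eta$ at every sufficiently large distance from the boundary. From there (\ref{eqn:contract}) makes them decay exponentially. The conditional law of $x \res D_m$ has density proportional to $\prod_{v \in S_m} (1 + \ell_v(x(v)))$, so it converges exponentially as well.
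\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:models}]
In case (i), weak spatial mixing is known \cite{We06}. In the other cases, uniqueness of the Gibbs measure gives the uniform convergence in Proposition \ref{prop:test} by compactness. Also $P_g - \Pi = \theta^{|g|} (I - \Pi)$, which is summable when $(2r - 1) |\theta| < 1$. For colorings we have $\theta = -1 / (q - 1)$, and uniqueness for $q \geq 2r + 1$ is a theorem of Jonasson \cite{Jo02}.
\end{proof}

We end with three things that this paper does not do.

First, we do not decide whether every measurable direct factor of a Bernoulli shift over a free group is Bernoulli. Theorem \ref{thm:rewire} is available for that problem. What is missing is an analogue of Proposition \ref{prop:cut}, since a measurable isomorphism gives no control on windows.

Second, we do not treat chains outside the uniqueness region. The ferromagnetic Ising chain has weak spatial mixing when $(2r - 1) \theta < 1$, whereas it is a factor of a Bernoulli shift exactly when $(2r - 1) \theta^2 \leq 1$ \cite{Ly17,OAI26}. Between these thresholds, changing one symbol must change infinitely many others in expectation. So Proposition \ref{prop:root} fails there.

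Third, the rewiring uses freeness in an essential way. An edge can be moved only because it lies in no relation. Groups such as $\mathrm{SL}_3(\Z)$ will require a different idea.

\end{document}
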